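\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dth}{\partial_\theta}

\begin{document}

\title{Wave operators for the Zakharov system in space dimension 2\\ with large wave data and large Schr\"odinger data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct wave operators for the Zakharov system in space dimension 2. Every sufficiently regular and localized asymptotic state of finite energy is attained by a solution defined for large times. No restriction is placed on the size of either component or on the support of the Fourier transforms. The solution approaches the free one at the rate $t^{-\lambda}$ for every $\lambda<1/2$, and it is the only one to do so with some $\lambda>5/12$. Such a result was previously known only for zero wave data and small Schr\"odinger data.
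\end{abstract}

\noindent AMS Classification: Primary 35P25. Secondary 35B40, 35Q55.

\noindent Key words: Scattering theory, wave operators, Zakharov system, large data.

\section{Introduction}

The subject of this paper is the existence of wave operators for the Zakharov system (Z)$_2$ in space dimension 2,
\begin{equation}\label{Z}
i\partial_t u=-\tfrac12\Delta u+Au,\qquad (\partial_t^2-\Delta)A=\Delta|u|^2 .
\end{equation}
The unknowns are a complex function $u$ and a real function $A$ on $\R^{2+1}$. With $\omega=(-\Delta)^{1/2}$ and $N=A+i\omega^{-1}\partial_tA$, the system becomes
\begin{equation}\label{Z1}
i\partial_t u=-\tfrac12\Delta u+(\re N)u,\qquad i\partial_tN=\omega N+\omega|u|^2 .
\end{equation}
It conserves the $L^2$ norm of $u$ and the energy
\begin{equation}\label{energy}
E(u,N)=\int dx\,\Big\{\tfrac12|\nabla u|^2+\tfrac12|N|^2+(\re N)|u|^2\Big\}.
\end{equation}
The Cauchy problem is locally well posed in the energy space $H^1\oplus L^2$ \cite{BC,GTV}, and a solution in $\cC(I,H^1\oplus L^2)$ is determined by its value at one time \cite{MN}. Some large solutions blow up in finite time \cite{GM}.

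To construct the wave operator is to find, for a given asymptotic state $(u_+,N_+)$, a solution of \eqref{Z1} which behaves as $t\to+\infty$ like the free solution
\begin{equation}\label{free}
u_0(t)=U(t)u_+=e^{i(t/2)\Delta}u_+,\qquad N_0(t)=e^{-it\omega}N_+,\qquad A_0=\re N_0 .
\end{equation}
In space dimension 3 this problem is well understood. Ozawa and Tsutsumi \cite{OT2} solved it under a smallness or a support condition. Shimomura \cite{Sh} removed these conditions, Ginibre and Velo \cite{GV3} enlarged the class of states, and Spitz \cite{Sp} treated randomized states in the energy space. For the converse question, namely whether solutions of the Cauchy problem scatter, see \cite{GLNW,HPS} in dimension 3 and \cite{CN} in dimension 4.

In dimension 2, the only result on wave operators that we know of is Proposition 1.3 of \cite{GV3}. It requires that $N_+=0$ and that $u_+$ be small. These two restrictions, which are also discussed in the review \cite{GV2}, have different origins. First, a free wave in the plane decays only like $t^{-1/2}$ in $L^\infty$. As a potential in the Schr\"odinger equation, it therefore seems to lie half a power of $t$ beyond the limiting Coulomb case. Second, $u_0$ decays like $t^{-1}$, so that the linearized coupling between the two equations just fails to be integrable in time. A difficulty of the second kind has recently been overcome for the critical nonlinear Schr\"odinger equation, by means different from ours (see \cite{SW} and the references there).

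Here we remove both restrictions. We use the direct method which goes back to Ozawa \cite{Oz}, and our starting point is the idea by which Ginibre and Velo \cite{GV1} allowed for large wave data in the Wave-Schr\"odinger system in dimension 3. The asymptotic wave field is kept inside the Schr\"odinger operator. Being real, it does not affect the $L^2$ norm. The space time norms are estimated afterwards in terms of the $L^2$ norm, and the large constant which this produces is never iterated. In \cite{GV1} the second step relies on the bound $\|A_0(t)\|_\infty\le a/t$, which fails in our case. Two estimates make the idea applicable to (Z)$_2$.

(i) A free wave is concentrated near the light cone. We show that free Schr\"odinger solutions have traces on the cones $|x|=t+c$ which are $L^4$ in time and $L^2$ on circles (Lemma \ref{L1}). Measured in that norm, a potential of size $at^{-1/2}$ near the cone is exactly of limiting strength, and the argument of \cite{GV1} applies for any $a$ (Proposition \ref{Plin}).

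(ii) The Duhamel integral of the product of $u_0$ with a free wave is smaller than the trivial bound by almost a factor $t^{-1/2}$ (Lemma \ref{Lbil}). The coupling is therefore of short range, whatever the size of $u_+$.

The remaining tools are adapted from earlier work. The loss of derivatives in \eqref{Z} is avoided by estimating $\partial_tu$, as in \cite{OT1,GV3}. The quadratic terms are handled by pairing local energy decay with a radially weighted bound, as in \cite{KSS}. Strichartz inequalities with angular averaging are studied in \cite{Ta} and were applied to the Zakharov system in \cite{GLNW}. Strichartz inequalities with a free wave as potential were proved in dimension 4 in \cite{CHN}.

The construction has two steps.

\medskip\noindent\underline{Step 1}. We set $(u,N)=(u_0+v,N_0+B)$ and
\[
L=i\partial_t+\tfrac12\Delta-A_0 .
\]
Then \eqref{Z1} becomes
\begin{equation}\label{vB}
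\left\{\begin{array}{l}
Lv=(\re B)(u_0+v)+R_1,\\[4pt]
(i\partial_t-\omega)B=\omega\big(|v|^2+2\re\overline{u}_0v\big)+R_2,
\end{array}\right.
\end{equation}
with the remainders
\begin{equation}\label{rem}
R_1=A_0u_0,\qquad R_2=\omega|u_0|^2 .
\end{equation}
In Section 2 we solve \eqref{vB} with $(v,B)\to0$ at infinity by a contraction argument, assuming only decay estimates on $u_0$, $A_0$, $R_1$ and $R_2$, with arbitrary constants.

\medskip\noindent\underline{Step 2}. In Section 3 we derive these estimates from assumptions on the asymptotic state. Neither a phase nor a correction term has to be added to \eqref{free}.

\medskip
We need some notation for the statement. The norm in $L^r(\R^2)$ is $\|\cdot\|_r$, the Sobolev spaces are $W^k_r$ and $H^k=W^k_2$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. The space $H^{k,s}$ consists of the $f$ such that $\langle x\rangle^s\partial_x^\alpha f\in L^2$ for $|\alpha|\le k$. With $\dth=x_1\partial_2-x_2\partial_1$, we define $\cH^k$ by the norm
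\[
\|f\|_{\cH^k}=\|f\|_{H^k}+\|\dth f\|_{H^k}.
\]
The groups $U(t)$ and $e^{-it\omega}$ are isometric in $\cH^k$. Our main result is the following.

\begin{proposition}\label{main}
Let $u_+\in H^{3,3}$. Let $A_+$ be a real function and $V_+$ a real vector field, both in $H^{5,5}$. Let $\dot A_+=\nabla\cdot V_+$ and $N_+=A_++i\omega^{-1}\dot A_+$, and define $(u_0,N_0)$ by \eqref{free}.

\smallskip
(1) There exist $T\ge1$ and a solution $(u,N)\in\cC([T,\infty),\cH^2\oplus\cH^1)$ of \eqref{Z1} such that, for every $\lambda<1/2$ and all $t\ge T$,
\begin{equation}\label{rate}
\|u(t)-u_0(t)\|_{\cH^2}+\|N(t)-N_0(t)\|_{\cH^1}\le C_\lambda\,t^{-\lambda}.
\end{equation}

(2) Any solution in $\cC([T',\infty),\cH^2\oplus\cH^1)$ which satisfies \eqref{rate} for some $\lambda>5/12$ coincides with $(u,N)$ where both are defined.

\smallskip
(3) On any bounded set of states $(u_+,A_+,V_+)$ in $H^{3,3}\oplus H^{5,5}\oplus H^{5,5}$ one can use a single $T$, and the map $(u_+,A_+,V_+)\mapsto(u,N)(T)\in\cH^2\oplus\cH^1$ is Lipschitz continuous on that set.
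\end{proposition}

\begin{remark}
A Schwartz function $\dot A_+$ satisfies $\omega^{-1}\dot A_+\in L^2(\R^2)$ if and only if its integral vanishes, and it is then the divergence of a Schwartz vector field. Thus Proposition \ref{main} covers \emph{every} Schwartz state $(u_+,A_+,\dot A_+)$ of finite energy. In comparison with \cite{GV3} we use one more derivative, in the angular direction. States of infinite energy and asymptotic completeness are not considered here.
\end{remark}

\begin{remark}
Let $Q$ be the ground state of $-\Delta Q+Q=Q^3$, so that $\|u\|_4^4\le2\|Q\|_2^{-2}\|u\|_2^2\|\nabla u\|_2^2$ \cite{We}. We have $\|u(t)\|_2=\|u_+\|_2$ and
\[
2E=\|\nabla u\|_2^2-\|u\|_4^4+\|N+|u|^2\|_2^2 .
\]
If $2\|u_+\|_2^2<\|Q\|_2^2$, the conserved quantities therefore bound the norm in $H^1\oplus L^2$, for any $N_+$. The solution then extends to all times, and one obtains the wave operator in its traditional form $(u_+,N_+)\mapsto(u,N)(0)$. Proposition \ref{main} itself holds for any mass.
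\end{remark}

\section{The Cauchy problem with data at infinite time}

This section carries out Step 1. We begin with estimates for the free equations, then study the operator $L$, then estimate the products in \eqref{vB}, and finally solve that system.

Let $(r,\theta)$ be polar coordinates. For a function $f$ on $\R^2$ we set $[f](r)=\|f(r,\cdot)\|_{L^2(d\theta)}$ if $r>0$ and $[f](r)=0$ if $r\le0$, and
\[
\|f\|_*=\operatorname*{ess\,sup}_{r>0}\,r^{1/3}[f](r).
\]
For a function $v$ of space and time and for $c\in\R$, we denote by
\[
\gamma_cv(s)=|s+c|^{1/2}\,[v(s)](s+c)
\]
the $L^2$ norm of $v(s)$ on the circle $|x|=s+c$. For an interval $I$ we define
\[
\|v\|_{Y(I)}=\operatorname*{ess\,sup}_{c\in\R}\|\gamma_cv\|_{L^4(I)},\qquad
\|F\|_{Y'(I)}=\int_\R dc\,\|\gamma_cF\|_{L^{4/3}(I)},
\]
so that $\int_I\int|Fv|\,dx\,ds\le\|F\|_{Y'(I)}\|v\|_{Y(I)}$. Our basic norm is
\begin{equation}\label{S}
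\|v\|_{S(I)}=\|v\|_{L^\infty(I,L^2)}+\|v\|_{L^4(I,L^4)}+\big\|\,\|v\|_*\big\|_{L^3(I)}+\|v\|_{Y(I)} .
\end{equation}
It is invariant under rotations and time translations.

We use the Strichartz inequality \cite{Ya}: if $v\in\cC(I,L^2)$, $(i\partial_t+\frac12\Delta)v=F_1+F_2$ and $s\in I$, then
\begin{equation}\label{Str}
\|v\|_{L^4(I,L^4)}\le C\big(\|v(s)\|_2+\|F_1\|_{L^1(I,L^2)}+\|F_2\|_{L^{4/3}(I,L^{4/3})}\big).
\end{equation}
We also use two bounds on Bessel functions, valid for all $m\in\mathbb Z$ and $z>0$:
\begin{equation}\label{Bes}
|J_m(z)|\le z^{-1/3},\qquad |J_m(z)|\le|z^2-\mu_m|^{-1/4},
\end{equation}
where $\mu_0=0$ and $\mu_m=m^2-1/4$ for $m\ne0$. The first one is due to Landau \cite{La}. The second one is due to Szeg\H{o} for $m=0$ and to Krasikov for $m\neq0$; see Section 3 of \cite{Kr}.

\begin{lemma}\label{L1}
For all $f\in L^2$ and all bounded intervals $I$,
\begin{align}
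\|U(s)f\|_{S(\R)}&\le C\|f\|_2,\label{freeS}\\
\big\||x|^{-1/3}e^{-is\omega}f\big\|_{L^2(I,L^2)}&\le C|I|^{1/6}\|f\|_2 .\label{freeW}
\end{align}
\end{lemma}

\begin{proof}
By density we may take $f$ in the Schwartz class. The first two terms of \eqref{S} are covered by unitarity and \eqref{Str}. Write $f=\sum_m f_m(r)e^{im\theta}$. The operator $U(s)$ is the convolution with $K(s,x)=(2\pi is)^{-1}e^{i|x|^2/2s}$, so that for $s>0$
\begin{equation}\label{modes}
|(U(s)f)_m(r)|=s^{-1}\Big|\int_0^\infty e^{iq^2/2s}J_m(rq/s)f_m(q)\,q\,dq\Big| .
\end{equation}
The first bound in \eqref{Bes} and the Minkowski inequality in $\ell^2_m$ give
\[
\|U(s)f\|_*\le C|s|^{-2/3}\int_0^\infty q^{-1/3}[f](q)\,q\,dq ,
\]
and the same holds for $s<0$ by conjugation. The norm $\|\cdot\|_*$ is the dual of the norm on the right, and convolution with $|s|^{-2/3}$ maps $L^{3/2}(\R)$ into $L^3(\R)$. The $TT^*$ argument therefore bounds the third term of \eqref{S}.

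For the last term, replacing $f$ by $U(-c)f$ reduces us to $c=0$. We put $r=s$ and $p=q^2/2$ in \eqref{modes} and find $|(U(s)f)_m(s)|=s^{-1}|g_m(1/s)|$, where
\[
g_m(\tau)=\int_0^\infty e^{i\tau p}J_m(\sqrt{2p})\,f_m(\sqrt{2p})\,dp .
\]
We apply the embedding $\dot H^{1/4}(\R)\subset L^4(\R)$ to $e^{-i\tau\mu_m/2}g_m(\tau)$ and use the second bound in \eqref{Bes}. This gives
\[
\|g_m\|_{L^4(\R)}^2\le C\int_0^\infty|2p-\mu_m|^{1/2}\,|(J_mf_m)(\sqrt{2p})|^2\,dp\le C\int_0^\infty|f_m(q)|^2q\,dq .
\]
Changing variables to $\tau=1/s$, we conclude that
\[
\int_0^\infty\big(\gamma_0(U(\cdot)f)(s)\big)^4ds=4\pi^2\int_0^\infty\Big(\sum_m|g_m(\tau)|^2\Big)^2d\tau
\le4\pi^2\Big(\sum_m\|g_m\|_{L^4}^2\Big)^2\le C\|f\|_2^4 .
\]
This proves \eqref{freeS}.

The estimate \eqref{freeW} is a form of local energy decay, and we include its proof. If $\tilde f_m$ is the Hankel transform of $f_m$, then
\[
(e^{-is\omega}f)_m(r)=\int_0^\infty e^{-is\kappa}J_m(\kappa r)\tilde f_m(\kappa)\,\kappa\,d\kappa .
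\]
The second bound in \eqref{Bes} gives $\int_0^RJ_m(\kappa r)^2r\,dr\le CR/\kappa$, uniformly in $m$. The Plancherel theorem in $s$ then yields
\[
\int_\R ds\int_{|x|\le R}|e^{-is\omega}f|^2dx\le CR\|f\|_2^2 .
\]
We use this on the shells $R/2<|x|\le R$ with $R=2^{-k}|I|$, $k\ge0$, and we use unitarity on $|x|>|I|$. The square of the left hand side of \eqref{freeW} is then at most $C(\sum_RR^{1/3}+|I|^{1/3})\|f\|_2^2\le C|I|^{1/3}\|f\|_2^2$.
\end{proof}

To pass from free solutions to Duhamel integrals we use a version of the argument of Christ and Kiselev \cite{CK}.

\begin{lemma}\label{Lpart}
Let $I$ be a compact interval and $Z\in\cC(I,L^2)$. Let $\mathcal P_0=\{I\}$, and let $\mathcal P_{n+1}$ be obtained by cutting each interval of $\mathcal P_n$ into two intervals. Assume that the largest oscillation of $Z$ on an interval of $\mathcal P_n$ tends to zero as $n\to\infty$, and set
\[
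\Sigma_n=\Big(\sum_{[s,s']\in\mathcal P_n}\|Z(s')-Z(s)\|_2^2\Big)^{1/2}.
\]
Then, for every $s_1\in I$,
\[
\|U(s)(Z(s)-Z(s_1))\|_{S(I)}\le C\sum_{n\ge1}\Sigma_n .
\]
\end{lemma}

\begin{proof}
Let $Z_n$ be the step function equal, on each interval of $\mathcal P_n$, to the value of $Z$ at its left end. Suppose that $[s,s'']\in\mathcal P_{n-1}$ is cut at $s'$. Then $Z_n-Z_{n-1}$ vanishes on $[s,s')$ and equals $Z(s')-Z(s)$ on $[s',s'')$. All the time exponents in \eqref{S} are at least 2, so \eqref{freeS} gives $\|U(\cdot)(Z_n-Z_{n-1})\|_{S(I)}\le C\Sigma_n$. Since $Z_n\to Z$ uniformly in $L^2$, summation and the Fatou lemma prove the claim for $s_1=\min I$. In particular $\|Z(s_1)-Z(\min I)\|_2\le C\sum\Sigma_n$ for every $s_1$, and the general case follows from \eqref{freeS}.
\end{proof}

We call an interval \emph{short} if it has the form $I=[t,t_1]$ with $1\le t<t_1\le2t$. Whenever a short interval $I$ is considered, $t$ and $t_1$ denote its ends. For $F\in L^1(I,L^2)$ we set
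\[
\|F\|_{D(I)}=\Big\|\int_s^{t_1}U(s-s')F(s')\,ds'\Big\|_{S(I)} .
\]
By \eqref{freeS} and the Minkowski inequality,
\begin{equation}\label{DL1}
\|F\|_{D(I)}\le C\|F\|_{L^1(I,L^2)} .
\end{equation}
The size of a free wave will be described by the weight
\[
w(s,x)=s^{-1/2}\langle|x|-s\rangle^{-3/2}.
\]

\begin{lemma}\label{Lpot}
Let $I$ be short and let $|V|\le aw$. Then
\begin{equation}\label{pot}
\|Vv\|_{D(I)}\le Ca\,\big(\ln(t_1/t)\big)^{1/2}\|v\|_{S(I)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $F=Vv$. We have $\gamma_cF(s)\le a\langle c\rangle^{-3/2}s^{-1/2}\gamma_cv(s)$. By the H\"older inequality, $\|F\|_{Y'(I)}$ is bounded by the right hand side of \eqref{pot}. It remains to show that $\|F\|_{D(I)}\le C\|F\|_{Y'(I)}$.

Let $Z(s)=\int_t^sU(-s')F(s')ds'$ and $\varphi(s)=\|F\|_{Y'([t,s])}^{4/3}$. The function $\varphi$ is continuous and nondecreasing. For $s<s'$, the dual of \eqref{freeS} and the Minkowski inequality give
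\[
\|Z(s')-Z(s)\|_2\le C\|F\|_{Y'([s,s'])}\le C\big(\varphi(s')-\varphi(s)\big)^{3/4}.
\]
Choose the $\mathcal P_n$ so that $\varphi$ increases by $2^{-n}\varphi(t_1)$ on each interval of $\mathcal P_n$. Then $\Sigma_n\le C2^{-n/4}\|F\|_{Y'(I)}$, and Lemma \ref{Lpart} with $s_1=t_1$ concludes the proof.
\end{proof}

We now add derivatives. The letter $\Gamma$ denotes any of the eight operators
\[
\dth^j\partial,\qquad j\in\{0,1\},\quad\partial\in\{1,\partial_t,\partial_1,\partial_2\}.
\]
They commute with $\partial_t$, $\Delta$ and $\omega$, and $\Gamma(fg)$ is a sum of products $(\Gamma'f)(\Gamma''g)$. Since $[\dth,\partial_1]=-\partial_2$ and $[\dth,\partial_2]=\partial_1$, the order of the two factors in $\Gamma$ is immaterial in the estimates. For short $I$ we define
\begin{align*}
\|f\|_{P(I)}&=\sum_{j=0,1}\big(\|\dth^jf\|_{L^\infty(I,L^2)}+\|\dth^jf\|_{L^4(I,L^4)}\big),\\
\|v\|_{X(I)}&=\sum_\Gamma\|\Gamma v\|_{S(I)}+\|\Delta v\|_{P(I)},\\
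\|F\|_{G(I)}&=\sum_\Gamma\|\Gamma F\|_{D(I)}+\|F\|_{P(I)} .
\end{align*}
Elements of $X(I)$ are required to lie in $\cC(I,\cH^2)\cap\cC^1(I,\cH^0)$. Elements of $G(I)$ are required to satisfy $F\in\cC(I,\cH^0)$ and $\Gamma F\in L^1(I,L^2)$. The space $X(I)$ is complete, and its norm controls $v$ and $\dth v$ in $L^\infty(I,H^2)\cap L^4(I,W^2_4)$. Given $T\ge1$ and $\lambda>0$, we set
\[
\|v\|_{X,\lambda}=\sup\big\{t^\lambda\|v\|_{X(I)}:\ I=[t,t_1]\subset[T,\infty)\ \text{short}\big\},
\]
and we define $\|\cdot\|_{S,\lambda}$, $\|\cdot\|_{D,\lambda}$ and $\|\cdot\|_{G,\lambda}$ in the same way.

\begin{proposition}\label{Plin}
Let $A_0$ be real and assume that, for some $a>0$,
\begin{equation}\label{HA}
|\Gamma A_0(s,x)|\le a\,w(s,x)\qquad\text{for all }\Gamma,\ s\ge1,\ x\in\R^2 .
\end{equation}
The following statements hold, with constants depending only on $a$ and, in Part (3), on $\lambda$.

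\smallskip
(1) Let $I$ be short, $v\in\cC(I,L^2)$ and $Lv=F\in L^1(I,L^2)$. Then
\begin{align}
\|v\|_{S(I)}&\le C\big(\|v(t_1)\|_2+\|F\|_{D(I)}\big),\label{linS}\\
\|v(t)\|_2&\le\|v(t_1)\|_2+C\|F\|_{D(I)} .\label{linL2}
\end{align}

(2) If moreover $v\in\cC(I,\cH^2)\cap\cC^1(I,\cH^0)$ and $F\in G(I)$, then $v\in X(I)$ and
\begin{equation}\label{linX}
\|v\|_{X(I)}\le C\Big(\sum_\Gamma\|\Gamma v(t_1)\|_2+\|F\|_{G(I)}\Big).
\end{equation}

(3) Let $\lambda>0$, $T\ge1$ and $\|F\|_{G,\lambda}<\infty$. The equation $Lv=F$ has a unique solution $v\in\cC([T,\infty),L^2)$ with $\|v(t)\|_2\to0$ as $t\to\infty$, and
\begin{equation}\label{linglob}
\|v\|_{X,\lambda}\le C\|F\|_{G,\lambda}.
\end{equation}
\end{proposition}

\begin{proof}
Since $A_0$ is bounded and real, the Cauchy problem for $Lv=F\in L^1_{loc}L^2$ is well posed in $L^2$, and the solutions of $Lv=0$ have constant $L^2$ norm.

\underline{Part (1)}. By \eqref{DL1}, $\|v\|_{S(I)}$ is finite. Write $v=z+y$ with $z(s)=i\int_s^{t_1}U(s-s')F(s')ds'$. Then $\|z\|_{S(I)}=\|F\|_{D(I)}$, $y(t_1)=v(t_1)$ and $(i\partial_t+\frac12\Delta)y=A_0(y+z)$. By \eqref{freeS} and \eqref{pot}, we can cut $I$ into at most $C(1+a^2)$ intervals $I'=[s,s']$ on each of which
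\[
\|y\|_{S(I')}\le C\|y(s')\|_2+\tfrac12\big(\|y\|_{S(I')}+\|z\|_{S(I)}\big).
\]
Using these inequalities successively from right to left gives \eqref{linS}. Next write $v=v^{(1)}+v^{(2)}$, where $Lv^{(1)}=0$ and $v^{(2)}(t_1)=0$. Then $\|v^{(1)}(t)\|_2=\|v(t_1)\|_2$, and \eqref{linS} applied to $v^{(2)}$ gives \eqref{linL2}.

\underline{Part (2)}. We have
\begin{equation}\label{comm}
L\Gamma v=\Gamma F+\sum(\Gamma'A_0)\,\Gamma''v ,
\end{equation}
where each $\Gamma''$ has lower order than $\Gamma$. Hence \eqref{linS}, \eqref{pot} and induction on the order bound every $\|\Gamma v\|_{S(I)}$. The norm $\|\Delta v\|_{P(I)}$ is then bounded by means of
\begin{equation}\label{ell}
\Delta v=2(-i\partial_tv+A_0v+F).
\end{equation}

\underline{Part (3)}. Uniqueness follows from the conservation of the $L^2$ norm. For existence, assume at first only that $M=\|F\|_{D,\lambda}$ is finite. Let $T_k=2^kT$, and let $v_k$ solve $Lv_k=F$ with $v_k(T_k)=0$. Iterating \eqref{linL2}, we obtain for $j<k$ and all $s\geq T$
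\[
\|v_k(s)-v_j(s)\|_2=\|v_k(T_j)\|_2\le CM\sum_{l\ge j}T_l^{-\lambda}\le CMT_j^{-\lambda}.
\]
Thus $v_k$ converges uniformly in $L^2$ to a solution $v$ with $\|v(T_j)\|_2\le CMT_j^{-\lambda}$. By \eqref{linS} on the intervals $[T_j,T_{j+1}]$, we get $\|v(s)\|_2\le CMs^{-\lambda}$ for all $s\ge T$. A second use of \eqref{linS} gives
\begin{equation}\label{basic}
\|v\|_{S,\lambda}\le C\|Lv\|_{D,\lambda}.
\end{equation}
By uniqueness, \eqref{basic} holds for every $v\in\cC([T,\infty),L^2)$ which tends to zero at infinity and for which the right hand side is finite.

Now let $\|F\|_{G,\lambda}<\infty$. For $0<h\le1$, let $\tau_h$ be either the time translation or the rotation by $h$, let $\partial_*$ be its generator, and set $f^h=h^{-1}(\tau_hf-f)$. Then
\[
Lv^h=F^h+A_0^h\,\tau_hv .
\]
Here $F^h$ is an average of the $\tau_{h'}\partial_*F$ over $0<h'<h$, and $|A_0^h|\le Caw$. By \eqref{basic} and \eqref{pot}, $\|v^h\|_{S,\lambda}$ is bounded uniformly in $h$. Hence $s^\lambda\partial_*v\in L^\infty([T,\infty),L^2)$. This function solves \eqref{comm}, whose right hand side is in $L^1_{loc}L^2$. It is therefore continuous in $L^2$, and \eqref{basic} applies to it.

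This bounds $\partial_tv$ and $\dth v$. The same argument applied to $\dth v$ bounds $\partial_t\dth v$. By \eqref{ell}, $v\in\cC([T,\infty),\cH^2)$ and $\|\Delta v\|_{P(I)}\le Ct^{-\lambda}\|F\|_{G,\lambda}$. In particular the remaining $\Gamma v$ are continuous in $L^2$ and tend to zero, so that \eqref{comm}, \eqref{basic} and \eqref{pot} bound them as well.
\end{proof}

\begin{remark}
The coefficient 1 in front of $\|v(t_1)\|_2$ in \eqref{linL2} is where the idea of \cite{GV1} enters. Iterating \eqref{linS} instead would lose a power of $t$ that grows with $a$, whereas the sources available to us decay only like $t^{-\lambda}$ with $\lambda<1/2$.
\end{remark}

The next lemma is the one which allows for large $u_+$. The trivial estimate, obtained from \eqref{DL1}, corresponds to $\sigma=0$.

\begin{lemma}\label{Lbil}
Let $0<\sigma<1$, $\phi\in L^1\cap L^2$ and $f,\ \omega^{-\sigma}f\in L^2$. Let $F(s)=(U(s)\phi)(e^{\pm is\omega}f)$. Then, for every short interval $I$,
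\begin{equation}\label{bil}
\|F\|_{D(I)}\le C_\sigma\,t^{-\sigma/2}\,\|\phi\|_1\|\omega^{-\sigma}f\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
We normalize $\|\phi\|_1=1$ and set $Z(s)=\int_t^sU(-s')F(s')ds'$ for $s>0$. We first show that, if $\omega^{-1}f\in L^2$ and $\nu>1$, then
\begin{equation}\label{planch}
\int_0^\infty\|Z(\nu s)-Z(s)\|_2^2\,ds\le\pi^{-1}(1-1/\nu)\,\|\omega^{-1}f\|_2^2 .
\end{equation}
We have $U(s)\phi=\int\phi(y)K(s,\cdot-y)\,dy$, and translations commute with $U(s)$ and $\omega$. By the Minkowski inequality it suffices to prove \eqref{planch} with $K(s)$ in place of $U(s)\phi$. If $\hat g$ denotes the unitary Fourier transform of $g\in L^2$, a direct computation gives
\[
\big(U(-s)(K(s)g)\big)(x)=(2\pi)^{-1}s^{-2}e^{-i|x|^2/2s}\,\hat g(-x/s).
\]
For $g=e^{\pm is\omega}f$ we have $\hat g(-x/s)=e^{\pm i|x|}\hat f(-x/s)$, in which the phase does not depend on $s$. Write $x=-r\eta$ with $|\eta|=1$, and use $\kappa=r/s'$ as the integration variable in the definition of $Z$. We find
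\[
|Z(\nu s)-Z(s)|(x)=\frac1{2\pi r}\Big|\int_{r/\nu s}^{r/s}e^{-ir\kappa/2}\hat f(\kappa\eta)\,d\kappa\Big| .
\]
We square this and integrate with respect to $r\,dr\,d\eta\,ds$. At fixed $r$ we replace $s$ by $k=r/s$, so that $|ds|=rk^{-2}dk$. The limits of the inner integral then no longer depend on $r$, and we can apply the Plancherel theorem in $r$:
\begin{align*}
\int_0^\infty\|Z(\nu s)-Z(s)\|_2^2\,ds
&=\frac1{4\pi^2}\int d\eta\int_0^\infty\frac{dk}{k^2}\int_0^\infty dr\,\Big|\int_{k/\nu}^ke^{-ir\kappa/2}\hat f(\kappa\eta)\,d\kappa\Big|^2\\
&\le\frac1\pi\int d\eta\int_0^\infty\frac{dk}{k^2}\int_{k/\nu}^k|\hat f(\kappa\eta)|^2d\kappa\\
&=\frac{1-1/\nu}\pi\int d\eta\int_0^\infty|\hat f(\kappa\eta)|^2\,\frac{d\kappa}\kappa .
\end{align*}
This is \eqref{planch}.

For $h>0$ let
\[
d(h)=\Big(\int_{t/2}^{4t}\|Z(e^hs)-Z(s)\|_2^2\,\frac{ds}s\Big)^{1/2}.
\]
Since $\|F(s)\|_2\le s^{-1}\|f\|_2$, we have $d(h)\le Ch\|f\|_2$. By \eqref{planch} we also have $d(h)\le C(h/t)^{1/2}\|\omega^{-1}f\|_2$. We use the first bound for the part of $f$ with frequencies below $(ht)^{-1/2}$ and the second bound for the rest. This yields
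\begin{equation}\label{dh}
d(h)\le Ch^{1-\sigma/2}\,t^{-\sigma/2}\|\omega^{-\sigma}f\|_2 .
\end{equation}

For $\tau\in[t/2,t]$ the interval $[\tau,4\tau]$ contains $I$. Let $h_n=2^{-n}\ln4$, let $\mathcal P_n$ be the partition of $[\tau,4\tau]$ by the points $\tau e^{jh_n}$, $0\le j\le2^n$, and let $\Sigma_n(\tau)$ be the corresponding quantity in Lemma \ref{Lpart}. Since $d\tau/\tau$ is invariant under dilations,
\[
\int_{t/2}^t\Sigma_n(\tau)^2\,\frac{d\tau}\tau\le2^nd(h_n)^2 .
\]
By the Schwarz inequality and \eqref{dh},
\[
\int_{t/2}^t\sum_{n\ge1}\Sigma_n(\tau)\,\frac{d\tau}\tau\le C\sum_{n\ge1}2^{-n(1-\sigma)/2}\;t^{-\sigma/2}\|\omega^{-\sigma}f\|_2 .
\]
The series converges because $\sigma<1$. Hence $\sum_n\Sigma_n(\tau)\le C_\sigma t^{-\sigma/2}\|\omega^{-\sigma}f\|_2$ for at least one $\tau$. Lemma \ref{Lpart} on $[\tau,4\tau]$, with $s_1=t_1$, gives \eqref{bil}.
\end{proof}

For short $I$, let $W(I)$ be the space of $B\in\cC(I,\cH^1)$ such that $g=(i\partial_t-\omega)B$ is real valued and belongs to $L^1(I,\cH^1)$, with the norm
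\[
\|B\|_{W(I)}=\|B(t_1)\|_{\cH^1}+\|g\|_{L^1(I,\cH^1)} .
\]
Such a $B$ is a superposition of free waves cut off in time:
\begin{equation}\label{super}
B(s)=e^{-i(s-t_1)\omega}B(t_1)+i\int_I\mathbf 1_{s\le s'}\,e^{-i(s-s')\omega}g(s')\,ds' .
\end{equation}
In particular $\|B\|_{L^\infty(I,\cH^1)}\le\|B\|_{W(I)}$. Since $g$ is real, $\partial_t\re B=\re(-i\omega B)$. Therefore
\begin{equation}\label{tilde}
\Gamma\re B=\re\widetilde\Gamma B ,
\end{equation}
where $\widetilde\Gamma$ is obtained from $\Gamma$ by replacing $\partial_t$ with $-i\omega$. The operator $\widetilde\Gamma$ is bounded from $\cH^1$ to $L^2$ and commutes with functions of $\omega$.

On $u_0=U(\cdot)u_+$ we assume in this section that
\begin{equation}\label{Hu}
u_+\in\cH^2,\qquad\|u_+\|_{W^2_1}+\|\dth u_+\|_{W_1^2}\le c_1 .
\end{equation}

\begin{lemma}\label{Lprod}
Assume \eqref{Hu}. Let $I$ be short, $0<\sigma<1$, $B\in W(I)$ and $v,v'\in X(I)$. Then
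\begin{align}
\|(\re B)u_0\|_{G(I)}&\le Cc_1\|B\|_{L^\infty(I,\cH^1)},\label{p0}\\
\|(\re B)u_0\|_{G(I)}&\le C_\sigma c_1\,t^{-\sigma/2}\big(\|\omega^{-\sigma}B\|_{W(I)}+\|B\|_{W(I)}\big),\label{p1}\\
\|(\re B)v\|_{G(I)}&\le Ct^{1/3}\|B\|_{W(I)}\|v\|_{X(I)},\label{p2}\\
\|\overline u_0v\|_{L^1(I,\cH^2)}&\le Cc_1\|v\|_{X(I)},\label{p3}\\
\|\overline vv'\|_{L^1(I,\cH^2)}&\le Ct^{1/2}\|v\|_{X(I)}\|v'\|_{X(I)} .\label{p4}
\end{align}
\end{lemma}

\begin{proof}
Let $b=\re B$. Each $\Gamma u_0$, and each $\partial_x^\alpha\dth^ju_0$ with $|\alpha|\le2$ and $j\le1$, has the form $U(\cdot)\phi$ with $\phi\in L^2$ and $\|\phi\|_1\le Cc_1$. It is therefore bounded by $Cc_1/t$ on $I\times\R^2$. This gives \eqref{p3}. Since $H^1\subset L^4$, it also gives
\[
\|bu_0\|_{P(I)}\le Cc_1t^{-3/4}\|B\|_{L^\infty(I,\cH^1)} .
\]
The function $\Gamma(bu_0)$ is a sum of terms $(\re\widetilde\Gamma'B)\,\Gamma''u_0$. Estimating them by \eqref{DL1} gives \eqref{p0}. To obtain \eqref{p1}, we insert \eqref{super} in these terms and apply Lemma \ref{Lbil}, with both signs, on the short intervals $I$ and $[t,s']$. Here we use that $\|\mathbf 1_{s\le s'}F\|_{D(I)}=\|F\|_{D([t,s'])}$.

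Since $H^1(S^1)$ is an algebra, we have for $j\le1$
\[
[\dth^j(f_1f_2)]\le C\big([f_1]+[\dth f_1]\big)\big([f_2]+[\dth f_2]\big).
\]
Applying this to the products $bv$, $(\partial b)v$ and $b\,\partial v$, we get at each time
\[
\|\Gamma(bv)\|_2\le C\sum_{\Gamma',\Gamma''}\big\||x|^{-1/3}\Gamma'b\big\|_2\,\|\Gamma''v\|_* .
\]
By \eqref{tilde}, \eqref{super} and \eqref{freeW}, the first factor has norm at most $Ct^{1/6}\|B\|_{W(I)}$ in $L^2(I)$. The second factor has norm at most $\|v\|_{X(I)}$ in $L^3(I)$, and hence at most $t^{1/6}\|v\|_{X(I)}$ in $L^2(I)$. Thus $\|\Gamma(bv)\|_{L^1(I,L^2)}$ is bounded by the right hand side of \eqref{p2}. Moreover $\|bv\|_{P(I)}\le C\|B\|_{W(I)}\|v\|_{X(I)}$, because $\dth^jb\in L^\infty(I,L^2\cap L^4)$ and $\dth^jv\in L^\infty(I,L^\infty)\cap L^4(I,L^\infty)$. This proves \eqref{p2}.

Finally \eqref{p4} follows from $\|f_1f_2\|_{H^2}\le C\|f_1\|_{W^2_4}\|f_2\|_{W^2_4}$ and the H\"older inequality in time.
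\end{proof}

We can now solve the system \eqref{vB}. By a solution we mean a pair $(v,B)$ which is continuous with values in $\cH^2\oplus\cH^1$.

\begin{proposition}\label{Pnl}
Let $5/12<\lambda<1/2$ and $\beta=2\lambda-1/2$, so that $1/3<\beta<\lambda$. Let $A_0$ and $R_2$ be real. Assume \eqref{HA}, \eqref{Hu} and
\begin{equation}\label{HR}
\|R_1\|_{G(I)}\le r_1t^{-\lambda},\qquad\|R_2\|_{L^1([t,\infty),\cH^1)}\le r_2t^{-\lambda}
\end{equation}
for all $t\ge1$ and all short $I=[t,t_1]$. The constants $a$, $c_1$, $r_1$, $r_2$ are arbitrary.

\smallskip
(1) There exist $T\ge1$, depending only on $\lambda$ and on these constants, and a solution $(v,B)$ of \eqref{vB} on $[T,\infty)$ such that $\|v\|_{X,\lambda}<\infty$ and $\|B(t)\|_{\cH^1}\le Ct^{-\beta}$.

\smallskip
(2) Two solutions with $\|v\|_{X,\lambda}<\infty$ and $\|B(t)\|_2\to0$ coincide for large $t$.

\smallskip
(3) A solution with $\|v(t)\|_{\cH^2}+\|B(t)\|_{\cH^1}=O(t^{-\lambda})$ satisfies $\|v\|_{X,\lambda}<\infty$ if $T$ is large enough.
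\end{proposition}

\begin{proof}
Constants may depend on $\lambda$, $a$, $c_1$, $r_1$, $r_2$, but not on $T$ or on the number $M$ below.

\underline{Part (1)}. Let $M\ge1$ and $\|v\|_{X,\lambda}\le M$. Set $\rho=|v|^2+2\re\overline u_0v$. Summing \eqref{p3} and \eqref{p4} over the intervals $[2^kt,2^{k+1}t]$, we get for $t\ge T$
\begin{equation}\label{rho}
\|\rho\|_{L^1([t,\infty),\cH^2)}\le C\big(Mt^{-\lambda}+M^2t^{1/2-2\lambda}\big)\le CM^2t^{-\beta}.
\end{equation}
The solution of the second equation in \eqref{vB} which vanishes at infinity is $B=B_1+B_2$, where
\[
B_1(t)=i\int_t^\infty e^{-i(t-s)\omega}\omega\rho(s)\,ds,\qquad B_2(t)=i\int_t^\infty e^{-i(t-s)\omega}R_2(s)\,ds .
\]
Both $\omega$ and $\omega^{1-2\lambda}$ are bounded from $\cH^2$ to $\cH^1$. Hence, for short $I\subset[T,\infty)$,
\begin{equation}\label{Best}
\|B_1\|_{W(I)}+\|\omega^{-2\lambda}B_1\|_{W(I)}\le CM^2t^{-\beta},\qquad\|B_2\|_{W(I)}\le r_2t^{-\lambda}.
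\end{equation}

Let $F=(\re B)(u_0+v)+R_1$. We estimate its terms by \eqref{HR} and \eqref{p0}, by \eqref{p1} with $\sigma=2\lambda$, and by \eqref{p2} respectively:
\begin{align*}
\|R_1+(\re B_2)u_0\|_{G(I)}&\le Ct^{-\lambda},\\
\|(\re B_1)u_0\|_{G(I)}&\le CM^2t^{-\beta}\,t^{-\lambda},\\
\|(\re B)v\|_{G(I)}&\le CM^3t^{1/3-\beta}\,t^{-\lambda}.
\end{align*}
Let $\Phi(v)$ be the solution of $Lv'=F$ given by Proposition \ref{Plin}, Part (3). Then
\begin{equation}\label{self}
\|\Phi(v)\|_{X,\lambda}\le C_0+C_1M^3T^{1/3-\beta}.
\end{equation}

Let $\tilde v$ be a second function with $\|\tilde v\|_{X,\lambda}\le M$, and let $\delta=\|v-\tilde v\|_{X,\lambda}$. We have
\[
\rho-\tilde\rho=\re\big(\overline{(2u_0+v+\tilde v)}\,(v-\tilde v)\big).
\]
Hence $B-\tilde B=B_1-\tilde B_1$ satisfies the first estimate in \eqref{Best} with $M\delta$ in place of $M^2$. Furthermore
\[
F-\tilde F=\re(B_1-\tilde B_1)\,(u_0+v)+(\re\tilde B)(v-\tilde v).
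\]
By \eqref{p1}, \eqref{p2} and \eqref{linglob}, after enlarging $C_1$,
\begin{equation}\label{contr}
\|\Phi(v)-\Phi(\tilde v)\|_{X,\lambda}\le C_1M^2T^{1/3-\beta}\,\|v-\tilde v\|_{X,\lambda}.
\end{equation}
We choose $M=2C_0+1$ and then $T$ such that $C_1M^2T^{1/3-\beta}\le1/2$, which is possible since $\beta>1/3$. By \eqref{self} and \eqref{contr}, $\Phi$ is a contraction of the closed ball of radius $M$. Its fixed point, together with the associated $B$, is the required solution.

\underline{Part (2)}. For both solutions $B$ is given by the integrals above, and $v$ is a fixed point of $\Phi$. Let $M\ge1$ bound both norms $\|v\|_{X,\lambda}$. These norms do not increase with $T$, so \eqref{contr} with $T$ large gives the claim.

\underline{Part (3)}. Constants may now also depend on the solution. Let $b=\re B$ and $F=b(u_0+v)+R_1$. Then $F$ is continuous in $\cH^0$, with norm $O(t^{-\lambda})$. By the equation, $v$ is $\cC^1$ in $\cH^0$ and $\|\Gamma v(t)\|_2=O(t^{-\lambda})$ for all $\Gamma$. Since $\cH^2$ is an algebra, $B\in W(I)$ for every short $I$ in the domain of the solution.

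We check that $v\in X(I)$. By \eqref{tilde}, each term of $\Gamma(bv)$ is either in $L^\infty(I,L^2)$ or of the form $(\dth^jb)\,\Gamma''v$ with $\dth^jb\in L^\infty(I,L^4)$. Terms of the second kind belong to $L^\infty(I,L^{4/3})$, so \eqref{comm} and \eqref{Str} give $\Gamma v\in L^4(I,L^4)$ for all $\Gamma$. These terms then belong to $L^1(I,L^2)$. Hence $F\in G(I)$, and $v\in X(I)$ by Proposition \ref{Plin}, Part (2).

Let $t$ be large. For $t\le s<2t$ put $I_s=[s,2t]$ and $y(s)=\|B\|_{W(I_s)}$. The function $y$ is continuous, and its limit as $s\to2t$ is $O(t^{-\lambda})$. By \eqref{linX}, \eqref{HR}, \eqref{p0} and \eqref{p2},
\[
\|v\|_{X(I_s)}\le Ct^{-\lambda}+C_2t^{1/3}y(s)\|v\|_{X(I_s)} .
\]
If $C_2t^{1/3}y(s)\le1/2$, it follows that $\|v\|_{X(I_s)}\le Ct^{-\lambda}$. Then \eqref{p3}, \eqref{p4} and \eqref{HR} give $y(s)\le Ct^{-\beta}$, and hence $C_2t^{1/3}y(s)\le1/4$ for large $t$. By continuity these bounds hold down to $s=t$. Thus $\|v\|_{X([t,2t])}\le Ct^{-\lambda}$ for all large $t$.
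\end{proof}

\section{Estimates of the free wave and of the remainders, and end of the proof}

We now carry out Step 2, that is, we verify \eqref{HA}, \eqref{Hu} and \eqref{HR} for the states of Proposition \ref{main}. We first recall a classical pointwise bound for the wave equation, in the form that we need.

\begin{lemma}\label{Lwave}
Let $g\in\cC^1(\R^2)$ satisfy $|g|+|\nabla g|\le\langle x\rangle^{-4}$, and let $\psi(t)=\omega^{-1}\sin(\omega t)g$. Then $|\partial_t\psi|+|\nabla\psi|\le Cw$ for $t\ge1$.
\end{lemma}

\begin{proof}
Assume first that $g$ is supported in the unit disc. The Poisson formula reads
\[
2\pi\psi(t,x)=\int_{|x-y|<t}\frac{g(y)\,dy}{(t^2-|x-y|^2)^{1/2}}=t\int_{|z|<1}\frac{g(x-tz)\,dz}{(1-|z|^2)^{1/2}} .
\]
Thus $\psi=0$ for $|x|>t+1$. Differentiating the second expression gives, for all $x$,
\[
|\partial_t\psi|+|\nabla\psi|\le C\|g\|_{W^1_\infty}\,t^{-1/2}\int_{|y|\le1,\ |x-y|<t}(t-|x-y|)^{-1/2}dy\le C\|g\|_{W^1_\infty}\,t^{-1/2}.
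\]
For $|x|\le t-2$ we differentiate the kernel in the first expression instead, and obtain the bound $C\|g\|_\infty t^{-1/2}(t-|x|-1)^{-3/2}$. Altogether $|\partial_t\psi|+|\nabla\psi|\le C\|g\|_{W^1_\infty}w$.

In general we use a partition of unity to write $g=\sum_{k\in\mathbb Z^2}g_k$, with $g_k$ supported in $|x-k|\le1$ and $\|g_k\|_{W^1_\infty}\le C\langle k\rangle^{-4}$. Since $w(t,x-k)\le C\langle k\rangle^{3/2}w(t,x)$ and $\sum_k\langle k\rangle^{-5/2}<\infty$, the lemma follows.
\end{proof}

\begin{proposition}\label{Prem}
Let $(u_+,A_+,V_+)$ be as in Proposition \ref{main}. Set $m_1=\|u_+\|_{H^{3,3}}$ and $m_2=\|A_+\|_{H^{5,5}}+\|V_+\|_{H^{5,5}}$. Then \eqref{Hu} holds with $c_1=Cm_1$, and \eqref{HA} holds with $a=Cm_2$. For $0<\lambda<1/2$, for short $I$ and for $t\geq 1$, the remainders \eqref{rem} satisfy
\begin{equation}\label{Rest}
\|R_1\|_{G(I)}\le C_\lambda m_1m_2\,t^{-\lambda},\qquad\|R_2(t)\|_{\cH^1}\le Cm_1^2\,t^{-2}.
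\end{equation}
\end{proposition}

\begin{proof}
The bound \eqref{Hu} follows from the Schwarz inequality, since $\langle x\rangle^{-2}\in L^2$.

The free wave is
\[
A_0=\partial_t\big(\omega^{-1}\sin(\omega t)A_+\big)+\nabla\cdot\big(\omega^{-1}\sin(\omega t)V_+\big).
\]
The functions $\partial_kA_0$, $\partial_tA_0$ and $\dth A_0$ are given by the same formula, with $(A_+,V_+)$ replaced respectively by
\[
(\partial_kA_+,\partial_kV_+),\qquad(\nabla\cdot V_+,\nabla A_+),\qquad\big(\dth A_+,\ \dth V_++(V_{+,2},-V_{+,1})\big).
\]
Hence the pair associated with any $\Gamma A_0$ involves at most two derivatives of $(A_+,V_+)$ and at most one factor $x$. By the Sobolev inequality,
\[
|\partial_x^\alpha A_+|+|\partial_x^\alpha V_+|\le Cm_2\langle x\rangle^{-5}\qquad\text{for }|\alpha|\le3 .
\]
Lemma \ref{Lwave} therefore gives \eqref{HA}.

Both $N_+$ and $\dth N_+$ have the form $A'+i\omega^{-1}\nabla\cdot V'$ with $A',V'\in L^1\cap H^1$. They thus belong to $H^1$ and have bounded Fourier transforms. Since $|\xi|^{-\sigma}$ is locally square integrable in $\R^2$ for $\sigma<1$,
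\[
\|\omega^{-\sigma}N_0\|_{W(I)}=\|\omega^{-\sigma}N_+\|_{\cH^1}\le C_\sigma m_2\qquad\text{for }0\le\sigma<1 .
\]
The estimate of $R_1$ is now \eqref{p1} with $B=N_0$ and $\sigma=2\lambda$.

Finally $(x+it\nabla)u_0=U(t)(xu_+)$, so that
\[
\nabla|u_0|^2=2t^{-1}\im\big(\overline u_0\,U(t)(xu_+)\big).
\]
Since $\|\Gamma u_0(t)\|_\infty\le Cm_1/t$ and $\|xu_+\|_{\cH^1}\le Cm_1$, we obtain
\[
\|R_2(t)\|_{\cH^1}\le C\big\|\nabla|u_0(t)|^2\big\|_{\cH^1}\le Cm_1^2\,t^{-2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
By Proposition \ref{Prem}, the assumptions of Proposition \ref{Pnl} hold for every $\lambda\in(5/12,1/2)$.

\underline{Part (1)}. Fix $\lambda_0=4/9$. Let $(v,B)$ be the solution on $[T,\infty)$ given by Proposition \ref{Pnl} for $\lambda_0$, and set $(u,N)=(u_0+v,N_0+B)$. For $\lambda_0<\lambda<1/2$, the solution constructed with the exponent $\lambda$ also has a finite norm $\|\cdot\|_{X,\lambda_0}$. By Proposition \ref{Pnl}, Part (2), it coincides with $(v,B)$ for large $t$. Hence the left hand side of \eqref{rate} is $O(t^{-(2\lambda-1/2)})$. This proves \eqref{rate}, since $2\lambda-1/2\to1/2$ as $\lambda\to1/2$.

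\underline{Part (2)}. We may assume $\lambda<1/2$. By Parts (3) and (2) of Proposition \ref{Pnl}, the two solutions coincide for large $t$. They then coincide on their common interval, by uniqueness for the Cauchy problem at finite times \cite{MN}.

\underline{Part (3)}. With $\lambda=\lambda_0$, the numbers $M$ and $T$ in the proof of Proposition \ref{Pnl} depend only on upper bounds for $m_1$ and $m_2$. Consider two states in a bounded set, at distance $\varepsilon$, and mark the objects associated with the second one by a tilde. Then
\[
L(v-\tilde v)=\big(F(v)-F(\tilde v)\big)+\big(F(\tilde v)-\tilde F(\tilde v)\big)+(A_0-\tilde A_0)\tilde v .
\]
By \eqref{contr}, the first term contributes at most $\frac12\|v-\tilde v\|_{X,\lambda_0}$ to the norm of $v-\tilde v$. The second term is a sum of the multilinear expressions estimated in Propositions \ref{Pnl} and \ref{Prem}, each with one factor $u_0-\tilde u_0$ or $N_0-\tilde N_0$. Its norm $\|\cdot\|_{G,\lambda_0}$ is therefore at most $C\varepsilon$. The same bound holds for the third term by \eqref{pot}, since $|\Gamma(A_0-\tilde A_0)|\le C\varepsilon w$. Hence $\|v-\tilde v\|_{X,\lambda_0}\le C\varepsilon$ by \eqref{linglob}. The integral formula for $B$ and the estimates leading to \eqref{rho} and \eqref{Rest} then give $\|(B-\tilde B)(T)\|_{\cH^1}\le C\varepsilon$.
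\end{proof}

\begin{remark}
The condition $\lambda<1/2$ comes from Lemma \ref{Lbil}, and the condition $\lambda>5/12$ from the powers $t^{1/3}$ and $t^{1/2}$ in \eqref{p2} and \eqref{p4}. With \eqref{Str} alone both powers would be $t^{1/2}$, and no value of $\lambda$ would remain. The angular derivative is needed only to obtain the smaller power in \eqref{p2}. We do not claim that $5/12$, or the indices of the spaces $H^{3,3}$ and $H^{5,5}$, are optimal.
\end{remark}

\end{document}
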